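\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\check R}
\newcommand{\T}{{\mathsf T}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\bi}{\mathbf i}
\newtheorem{definition}{\sf Definition}
\newtheorem{proposition}{\sf Proposition}
\newtheorem{theorem}{\sf Theorem}
\newtheorem{lemma}{\sf Lemma}
{\theoremstyle{remark}\newtheorem{rem}{Remark}[section]}

\title{\bf The Corner Transfer Matrix Hypothesis\\ for Unitary Integrable Spin Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

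\begin{document}
\maketitle

\begin{abstract}
We prove Baxter's corner transfer matrix hypothesis for the spin chains defined by unitary solutions of the Yang-Baxter equation with a non degenerate crossing relation. A translation invariant state is a ground state if and only if its restriction to a half line is a KMS state of the boost $\sum_j j\,h_{j,j+1}$, at the inverse temperature fixed by crossing. The proof needs no spectral gap, no positivity of the weights and no Bethe Ansatz. It gives the exact entanglement Hamiltonian of the Heisenberg antiferromagnet and of its $SU(d)$ and higher spin analogues, and shows that their half line algebras are of type III$_1$. For the $U_q(A_r^{(1)})$ chain we obtain Koyama's formula for the order parameter in every translation invariant ground state.
\end{abstract}

\section{Introduction}

Much of what is known about correlations in solvable lattice models comes from Baxter's corner transfer matrices \cite{Bax}. Applied to a spin chain with Hamiltonian $\sum_j h_{j,j+1}$, this method predicts that the ground state restricted to a half line has density matrix
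\begin{equation}\label{CTM}
 \rho\ \propto\ e^{-\beta K},\qquad K=\sum_{j\ge1}j\,h_{j,j+1},
\end{equation}
where $\beta$ is read from the crossing relation of the $R$-matrix. The operator $K$ shifts the spectral parameter \cite{Tet,Tha}, so that \eqref{CTM} is a lattice form of the Bisognano-Wichmann theorem \cite{BW,IT}. It is also the source of the known entanglement spectra of integrable chains \cite{PKL,DEFV}.

The algebraic approach to these models starts from \eqref{CTM}. One identifies the half line with an integrable highest weight module, $K$ with its grading, and half lines of vertices with intertwiners \cite{DFJMN,JMN,Koy}. For the 8-Vertex model, the correlation functions are then reached through the Vertex-IRF transformation \cite{LP}. Buffenoir, Roche and Terras \cite{BRT} constructed this transformation at the universal level for $U_q(A_r^{(1)})$. They asked for its evaluation in integrable modules, with a view to applications to integrable systems. Such applications depend on \eqref{CTM}, which is what connects these modules to an actual lattice model.

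The usual derivation of \eqref{CTM} assumes that vertices pushed to infinity can be neglected, and it is presented as heuristic in \cite{JMN}. It is moreover designed for ordered phases. In a critical chain one does not expect any density matrix to exist. Free fermion chains can be treated directly \cite{DEFV}. For the XXZ chain, some consequences of \eqref{CTM} have been reached by the Bethe Ansatz \cite{KMT,Koz}, and the ground states have been studied by probabilistic methods \cite{ADCW,Rya,FK}. To our knowledge, the half line state of an interacting critical chain has not been identified before.

In the present work we prove \eqref{CTM} in the form which makes sense for all chains, namely the Kubo-Martin-Schwinger (KMS) condition. For the class of $R$-matrices of Definition~\ref{defR}, we show that
\begin{center}
\emph{a translation invariant state is a ground state if and only if\\ it is a KMS state at inverse temperature $\beta$ for the flow generated by $K$.}
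\end{center}
The class contains the rational $SU(d)$ chains, the integrable $SU(2)$ chains of any spin, the antiferromagnetic $U_q(A_r^{(1)})$ chains, and the repulsive XXZ and XYZ chains. For example, in every translation invariant ground state of the Heisenberg chain $\sum_j\mathbf S_j\cdot\mathbf S_{j+1}$, the modular Hamiltonian of the half line is exactly $4\sum_j j\,\mathbf S_j\cdot\mathbf S_{j+1}$.

The main difficulty is that nothing is known in advance about the ends of a long line of vertices. We show by Julia's lemma that, in a state of minimal energy, the ends contribute an analytic function which is not identically zero. We then insert many copies of an observable along the same line, and this function disappears on taking roots. Tensor powers were used to detect KMS states in \cite{PW,GL}. The use of functions which are real on both sides of a strip is borrowed from Florig's proof of Borchers' theorem \cite{Flo}.

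\bigskip
The article is organized as follows. Section 2 defines the class of $R$-matrices, gives the basic examples and introduces the boost. Section 3 contains the main theorem and the construction of the half line transfer matrix. Section 4 applies these results to the rational case and to the $U_q(A_r^{(1)})$ case. The properties of the boost are proved in the Appendix.

\section{Results on Unitary $R$-matrices}

\subsection{Definitions and generalities}

Let $\beta>0$ and $\Sigma=\{0\le\im u\le\beta/2\}$. We call $\R$ the lower line and $\R+i\beta/2$ the upper line. The letter $t$ always denotes a real number. Let $H^\infty$ be the algebra of bounded holomorphic functions in the interior of $\Sigma$. We use the following classical facts \cite{Gar}.
\begin{itemize}
\item[(H1)] A function of $H^\infty$ has boundary values almost everywhere and is bounded by their essential supremum. It is zero if they vanish on a set of positive measure. A bounded sequence has a subsequence which converges pointwise inside, and weakly-$*$ on both lines.
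\item[(H2)] A function of $H^\infty$ which is real on both lines is constant.
\item[(H3)] If $D\in H^\infty$ is outer, $Df\in H^\infty$, and the boundary values of $f$ are bounded, then $f\in H^\infty$.
\end{itemize}

Let $V=\C^d$, $d\ge2$, and let $P$ be the flip of $V\otimes V$. For $R\in\End(V\otimes V)$ we write $\cR=PR$, and $R^\T$ for the transpose in the second factor. We denote by $\cR_j$ the operator $\cR$ acting on the sites $j,j+1$.

\begin{definition}\label{defR}{\em Crossing unitary $R$-matrix}\par\noindent
A function $R(u)$, holomorphic near $\Sigma$ and bounded on $\Sigma$, is a crossing unitary $R$-matrix if
\begin{enumerate}
\item $\cR(0)=1$ and $\cR_1(s)\cR_2(s+t)\cR_1(t)=\cR_2(t)\cR_1(s+t)\cR_2(s)$ for real $s,t$;
\item $R(u)$ is unitary on the lower line and $R(u)^\T$ is unitary on the upper line.
\end{enumerate}
It is non degenerate if $D(u)=\det R(u)^\T$ is an outer function. Its local Hamiltonian is the self-adjoint operator $h=-i\cR'(0)$.
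\end{definition}

\begin{rem}\label{normalization}
In practice one has a solution $R_0$, with $\log\|R_0(u)\|=O(1+|u|)$ on $\Sigma$, for which condition 2 holds up to positive scalar functions. Let $\log|\kappa|$ be the Poisson integral of the logarithms of these scalars. It defines a holomorphic function $\kappa$ without zeros, and $R=R_0/\kappa$ satisfies condition 2. It is bounded by the Phragm\'en-Lindel\"of principle. This $\kappa$ is the solution of the inversion relations of \cite{Str,Bax}, and it only shifts $h$ by a constant.

If $D$ has no zero in the open strip, its inner factor can only come from the two ends. Such a factor forces a doubly exponential decay on the middle line, which does not occur in the examples below. For them, non degeneracy just means that $R_0(u)^\T$ is invertible in the open strip.
\end{rem}

Let $\A=\bigotimes_{j\ge1}\End(V)$ be the $C^*$-algebra of the half line, $\A_n$ the algebra of the first $n$ sites, and $\theta(A)=1\otimes A$ the shift. A translation invariant state of the infinite chain is the same thing as a state $\omega$ of $\A$ with $\omega\circ\theta=\omega$. We call it an \emph{invariant} state, and we write $\omega(h)$ for $\omega(h_1)$. It is a ground state of $\sum_jh_j$ if and only if it minimizes $\omega(h)$ among invariant states \cite[Thm.~6.2.58]{BR}.

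An extremal invariant state is called ergodic. Its GNS vector $\Omega$ satisfies, uniformly in $m$,
\begin{equation}\label{ergodic}
 \lim_{M\to\infty}\Big\|\frac1M\sum_{j=m}^{m+M-1}\theta^j(Y)\Omega-\omega(Y)\Omega\Big\|=0,\qquad Y\in\A .
\end{equation}

\subsection{Basic examples}\label{examples}

We give $R_0$ in each case. The Yang-Baxter equations are the classical ones \cite{Bax,KRS,Jim}, and $e_{ij}$ denotes the matrix units.

\paragraph{Rational $SU(d)$ chain.} Let $\cR_0=1+iuP$. The eigenvalues of $R_0^\T$ are $iu$ and $d+iu$. They have the same modulus for $\im u=d/2$ and do not vanish in between. Hence $R$ is non degenerate, $\beta=d$, and $h=P$ up to a constant.

\paragraph{Rational chain of spin $s$.} Let $d=2s+1$ and let $P_j$ be the projector on total spin $j$. Put $\cR_0=\sum_{j=0}^{2s}\prod_{l\le j}(l+iu)\prod_{l>j}(l-iu)\,P_j$, with $1\le l\le 2s$. By crossing symmetry, $R_0(u)^\T$ is unitarily conjugate to $\pm R_0(i-u)$. Hence $\beta=2$, and $R$ is non degenerate since $R_0(i-u)$ is singular only for $u=i(1\pm l)$.

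\paragraph{6-Vertex and 8-Vertex models.} For Baxter's weights $\mathsf a,\mathsf b,\mathsf c,\mathsf d$, the eigenvalues of $R_0^\T$ are $\mathsf a\pm\mathsf c$ and $\mathsf b\pm\mathsf d$. Put $v=-iu$. The weights $\sin(\mu-v),\,-\sin v,\,\sin\mu,\,0$, with $0<\mu<\pi$, give the critical XXZ chain. Here $\beta=2\mu$ and, up to a constant,
\begin{equation*}
 \beta h=\frac{4\mu}{\sin\mu}\,(S^x\otimes S^x+S^y\otimes S^y+\cos\mu\,S^z\otimes S^z).
\end{equation*}
This solution is non degenerate for $\mu\le\pi/2$. The elliptic weights $\mathrm{snh}(\lambda-v)$, $\mathrm{snh}\,v$, $\mathrm{snh}\,\lambda$, $k\,\mathrm{snh}\,\lambda\ \mathrm{snh}\,v\ \mathrm{snh}(\lambda-v)$ of \cite[\S10.4]{Bax} give the XYZ chain, with $\beta=2\lambda$. This solution is non degenerate when $2\lambda$ does not exceed the quarter period $I'$.

\paragraph{The $U_q(A_r^{(1)})$ chain.} Let $d=r+1$, $q=-x$ with $0<x<1$, and $z=e^{iu}$. In the principal gradation, the $R$-matrix of the evaluation representation is
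\begin{equation}\label{Rtrig}
 \cR_0=(z^d-x^2)\sum_ie_{ii}\otimes e_{ii}+\sum_{i\ne j}\Big(x(1-z^d)\,e_{ij}\otimes e_{ji}+(1-x^2)\,z^{[j-i]}\,e_{ii}\otimes e_{jj}\Big),
\end{equation}
where $[j-i]\in\{1,\dots,d-1\}$ is the residue modulo $d$. For $|z|=1$ it is $|z^d-x^2|$ times a unitary. The matrix $R_0^\T$ is normal, with eigenvalues
\begin{equation}\label{eigen}
 x(1-z^d)\qquad\text{and}\qquad(1-z^d)\,\frac{\eta z-x^2}{1-\eta z}\quad(\eta^d=1).
\end{equation}
They have the same modulus for $|z|=x$ and do not vanish for $x\le|z|<1$. Hence $R$ is non degenerate and $e^{-\beta}=x^2$.

\subsection{The boost}

Let $K_N=\sum_{j<N}jh_j$ and $U_N(u)=\cR_1(u)\cR_2(u)\cdots\cR_N(u)$. The following proposition is a precise form of the boost property of \cite{Tet,Tha}. It is proved in the Appendix.

\begin{proposition}\label{boost}
The limit $\sigma_t(A)=\lim_Ne^{itK_N}Ae^{-itK_N}$ exists for all $A\in\A$ and defines a strongly continuous group of automorphisms. Let $\sigma^{(n)}_t=\id^{\otimes n}\otimes\sigma_t$ and $\alpha_t=\sigma^{(1)}_{-t}\circ\sigma_t$. Then
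\begin{equation}\label{alpha}
 \alpha_t(A)=U_N(t)\,A\,U_N(t)^{-1},\qquad A\in\A_N .
\end{equation}
\end{proposition}

For fixed $n$, let $Q_j=\cR_{j+n-1}\cdots\cR_{j+1}\cR_j$. The product $Q_1\cdots Q_N$ describes $n$ parallel lines crossing $N$ sites. Applying \eqref{alpha} $n$ times gives
\begin{equation}\label{cabled}
 \sigma^{(n)}_{-t}\sigma_t(A)=\Ad_{Q_1(t)\cdots Q_N(t)}(A),\qquad A\in\A_N .
\end{equation}
When automorphisms converge strongly to an automorphism, so do their inverses. Since $\sigma^{(n)}$ is trivial on $\A_n$, we get, in norm,
\begin{equation}\label{boostB}
 \sigma_{-t}(B)=\lim_{N\to\infty}\Ad^{-1}_{Q_1(t)\cdots Q_N(t)}(B),\qquad B\in\A_n .
\end{equation}

We call a state $\psi$ a \emph{KMS state} if $\psi(A\,\sigma_{i\beta}(B))=\psi(BA)$ for all $A$ and all $\sigma$-entire $B$. Such states form a compact convex set. It is not empty, because it contains the limit points of the Gibbs states of $K_N$ \cite[\S5.3.1]{BR}. The modular group of a KMS state is $s\mapsto\sigma_{-\beta s}$, which is the meaning we give to \eqref{CTM}.

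\begin{lemma}\label{criterion}
Let $\psi$ be a $\sigma$-invariant state. Assume that, for all local $A$ and $B$, the function $t\mapsto\psi(\sigma_{-t}(B)A)$ extends to a function of $H^\infty$ bounded on the upper line by $\psi(A^*A)^{1/2}\psi(B^*B)^{1/2}$. Then $\psi$ is a KMS state.
\end{lemma}

\begin{proof}
By density the hypothesis extends to all $A,B\in\A$. Let $B$ be entire, and let $A=\sigma_{-i\beta/2}(B)^*$. The bound at $u=i\beta/2$ gives $\psi(A^*A)\le\psi(B^*B)$. Since $B=\sigma_{-i\beta/2}(A)^*$, the opposite inequality holds too. By polarization, $\psi(BA)=\psi(\sigma_{-i\beta/2}(A)\,\sigma_{i\beta/2}(B))$ for all entire $A,B$. This is the KMS condition.
\end{proof}

\section{Ground States and the KMS Condition}

\begin{theorem}\label{main}
Let $R$ be a crossing unitary $R$-matrix.
\begin{enumerate}
\item Every invariant state satisfies $\omega(h)\ge0$. If $\omega(h)=0$, then $\omega$ is a KMS state.
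\item If $R$ is non degenerate, invariant KMS states exist, and they all satisfy $\omega(h)=0$.
\end{enumerate}
Therefore, if $R$ is non degenerate, an invariant state is a ground state if and only if it is a KMS state of the boost at inverse temperature $\beta$.
\end{theorem}

\begin{rem}
In the notation of Remark~\ref{normalization}, $\omega(h)=0$ says that the ground state energy has the value predicted by the inversion relations. Part 1 also applies to a degenerate $R$-matrix whenever this value is known by other means. Some condition is needed in part 2. Indeed, the critical XXZ weights are also crossing unitary for $\beta=2\mu+2\pi$, and a state cannot be KMS at two temperatures for a non trivial flow.
\end{rem}

The two parts are proved in the next two subsections, through a series of lemmas.

\subsection{From zero energy to the KMS condition}

Fix $n$, a finite family $(B_i)$ in $\A_n$, and positions $0\le j_1<\dots<j_k<N$. For $\bi=(i_1,\dots,i_k)$ we insert the $B_i$ on the $n$ lines:
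\begin{equation*}
 Q_\bi(u)=Q_1\cdots Q_{j_1}\,\theta^{j_1}(B_{i_1})\,Q_{j_1+1}\cdots Q_{j_k}\,\theta^{j_k}(B_{i_k})\,Q_{j_k+1}\cdots Q_N .
\end{equation*}

\begin{lemma}\label{rowbound}
The norm of $\sum_\bi Q_\bi Q_\bi^*$ is at most $\|\sum_iB_iB_i^*\|^k$ on the lower line, and at most $d^{2n}\|\sum_iB_i^*B_i\|^k$ on the upper line.
\end{lemma}

\begin{proof}
On the lower line the $Q_j$ are unitary, which gives the first bound. Moving all the flips to the left, we get
\begin{equation*}
 Q_\bi=\Pi\;L_1\cdots L_{j_1}B_{i_1}L_{j_1+1}\cdots L_{j_k}B_{i_k}L_{j_k+1}\cdots L_N,\qquad L_j=R_{j,N+n}\cdots R_{j,N+1}.
\end{equation*}
Here $\Pi$ is a permutation of the sites, and the $B_i$ now act on the space $W$ of the last $n$ sites. Apart from $W$, these factors act on distinct sites. The transposition $\T$ in $W$ therefore reverses their order and transposes each of them.

Now $L_j^\T=R^\T_{j,N+n}\cdots R^\T_{j,N+1}$ is unitary on the upper line, and $\sum_iB_i^\T(B_i^\T)^*=(\sum_iB_i^*B_i)^\T$. So the row of operators $((\Pi^{-1}Q_\bi)^\T)_\bi$ has norm at most $\|\sum_iB_i^*B_i\|^{k/2}$. The transposition of $\End(W)$ has completely bounded norm $d^n$, which gives the second bound.
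\end{proof}

\begin{lemma}\label{julia}
Let $\omega$ be an invariant state and $g_N(u)=\omega(Q_1(u)\cdots Q_N(u))$. Then $\omega(h)\ge0$. If $\omega(h)=0$, the sequence $g_N$ is bounded in $H^\infty$ and none of its limit points is the zero function.
\end{lemma}

\begin{proof}
By Lemma~\ref{rowbound} with $k=0$, we have $|g_N|\le1$ on the lower line and $|g_N|\le d^n$ on the upper line. Let $\lambda=(2n/\beta)\log d$ and $f_N(u)=e^{i\lambda u}g_N(u)$. Then $|f_N|\le1$ on $\Sigma$, and
\begin{equation*}
 f_N(0)=1,\qquad f_N'(0)=i\,(\lambda+nN\omega(h)).
\end{equation*}
Since $|f_N(iy)|\le1$ for small $y>0$, we have $\lambda+nN\omega(h)\ge0$ for all $N$. Hence $\omega(h)\ge0$.

If $\omega(h)=0$, the derivative does not depend on $N$. The map $\xi=e^{2\pi u/\beta}-1$ sends the open strip onto the upper half plane. Julia's lemma at $\xi=0$ gives, for $u=iy$,
\begin{equation*}
 |1-f_N(iy)|^2\le\frac{|1-f_N(iy)|^2}{1-|f_N(iy)|^2}\le\frac{\lambda\beta}{2\pi}\,\frac{|\xi|^2}{2\,\im\xi}=\frac{\lambda\beta}{2\pi}\tan\frac{\pi y}{\beta}.
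\end{equation*}
For a small fixed $y$, the numbers $g_N(iy)$ thus stay away from $0$.
\end{proof}

\begin{lemma}\label{power}
Let $\omega$ be ergodic with $\omega(h)=0$, and let $(A_i)$, $(B_i)$ be finite families in $\A_n$. Then $F(t)=\sum_i\omega(\sigma_{-t}(B_i)A_i)$ extends to a function of $H^\infty$. Almost everywhere on the upper line,
\begin{equation}\label{Fbound}
 |F|^2\le ab,\qquad a=\omega\Big(\sum_iA_i^*A_i\Big),\quad b=\Big\|\sum_iB_i^*B_i\Big\| .
\end{equation}
\end{lemma}

\begin{proof}
We let $N\to\infty$ along a sequence for which $g_N\to g$ in the sense of (H1). By Lemma~\ref{julia}, $g\ne0$. Fix $k\ge1$ and let $M$ be the integer part of $N/(2k+1)$. Let $\Av$ denote the average over all positions with $(2l-1)M\le j_l<2lM$, for $l=1,\dots,k$. Define
\begin{equation*}
 G_N(u)=\Av\sum_\bi\omega\big(Q_\bi(u)A_\bi\big),\qquad A_\bi=\theta^{j_1}(A_{i_1})\cdots\theta^{j_k}(A_{i_k}).
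\end{equation*}
For large $N$ the factors of $A_\bi$ have disjoint supports, so \eqref{ergodic} gives $\Av\sum_\bi\omega(A_\bi^*A_\bi)\to a^k$. We apply the Cauchy-Schwarz inequality and Lemma~\ref{rowbound}. It follows that $G_N$ is bounded in $H^\infty$, and that any limit point $G^{(k)}$ satisfies
\begin{equation}\label{Gk}
 |G^{(k)}|\le(ab')^{k/2}\ \text{ on the lower line},\qquad|G^{(k)}|\le d^n(ab)^{k/2}\ \text{ on the upper line},
\end{equation}
where $b'=\|\sum_iB_iB_i^*\|$.

We now compute $G^{(k)}$ on the lower line. Move the insertions to the right of $Q_N$, starting with the last one. Since $N-j_l\ge M\to\infty$, \eqref{boostB} gives, in norm and uniformly in the positions,
\begin{equation*}
 Q_\bi(t)=Q_1\cdots Q_N\;\theta^{j_1}(\sigma_{-t}B_{i_1})\cdots\theta^{j_k}(\sigma_{-t}B_{i_k})+o(1).
\end{equation*}
For $l<l'$, the element $\theta^{j_l}(A_{i_l})$ commutes with $\theta^{j_{l'}}(\A)$. With $Y=\sum_i\sigma_{-t}(B_i)A_i$, we obtain
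\begin{equation*}
 G_N(t)=\omega\big(Q_1\cdots Q_N\;\Av\,\theta^{j_1}(Y)\cdots\theta^{j_k}(Y)\big)+o(1)=g_N(t)F(t)^k+o(1).
\end{equation*}
The second equality follows from \eqref{ergodic}, applied $k$ times, because $Q_1\cdots Q_N$ is unitary. Hence $G^{(k)}=gF^k$ almost everywhere on the lower line.

We extend $F$ to the strip as the meromorphic function $G^{(1)}/g$. By (H1), $G^{(k)}=gF^k$ then holds in the whole strip. At the interior points where $g\ne0$, we take $k$-th roots in \eqref{Gk} and let $k\to\infty$. This gives $|F|^2\le a\max(b,b')$, so that $F\in H^\infty$. Since $g\ne0$ almost everywhere on the upper line, the same limit gives \eqref{Fbound}.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{main}]
By Lemma~\ref{julia}, the invariant states with $\omega(h)=0$ form a closed face of the set of invariant states. By the Krein-Milman theorem we may assume that $\omega$ is ergodic. For $A,B\in\A_n$, let $F_{B,A}$ be the extension of $\omega(\sigma_{-t}(B)A)$.

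We first show that $\omega$ is $\sigma$-invariant. The space $\A_n$ is finite dimensional. So, for almost every $u$ on the upper line, \eqref{Fbound} shows that the linear form $B\mapsto F_{B,1}(u)$ has norm at most $1$. It takes the value $1$ at $B=1$, so it is a state. For self-adjoint $B$, the function $F_{B,1}$ is therefore real on both lines. By (H2) it is constant, equal to $\omega(B)$.

Next we apply Lemma~\ref{power}, for small $\epsilon>0$, to
\begin{equation*}
 (B_1,A_1)=\big((1-\epsilon^2B^*B)^{1/2},\,1\big),\qquad(B_2,A_2)=(\epsilon B,\epsilon A).
\end{equation*}
Here $b=1$. We get $|\omega(B_1)+\epsilon^2F_{B,A}|^2\le1+\epsilon^2\omega(A^*A)$ on the upper line. The terms of order $\epsilon^2$ give
\begin{equation*}
 2\,\mathrm{Re}\,F_{B,A}\le\omega(B^*B)+\omega(A^*A).
\end{equation*}
Multiplying $A$ by a complex scalar and optimizing, we find $|F_{B,A}|^2\le\omega(B^*B)\,\omega(A^*A)$. We conclude by Lemma~\ref{criterion}.
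\end{proof}

\subsection{From the KMS condition to zero energy}

In this subsection $R$ is non degenerate.

\begin{lemma}\label{shift}
If $\varphi$ is a KMS state, so is $\psi=\varphi\circ\theta$.
\end{lemma}

\begin{proof}
Let $A,B\in\A_n$. We have $U_n=\Pi L$, where $L=R_{1,n+1}\cdots R_{n,n+1}$ and $\Pi$ is the cyclic permutation such that $\Pi B=\theta(B)\Pi$. Let $(X_i)$ be a basis of $\End(V)$, and let $\T$ be the transposition on site $n+1$. Where $D(u)\ne0$, we define $C_i(u)\in\A_n$ by
\begin{equation}\label{Ci}
 (L^\T)^{-1}\,B\,L^\T=\sum_iC_i(u)\otimes X_i^\T .
\end{equation}
Since $L^\T=R^\T_{n,n+1}\cdots R^\T_{1,n+1}$, the functions $D^nC_i$ are bounded and holomorphic.

Multiplying by $L^\T$ and transposing back gives $BL=\sum_i(X_i)_{n+1}LC_i$. By \eqref{alpha}, this means that $\theta(B)=\sum_iX_i\,\alpha_t(C_i(t))$, where $X_i$ now acts on site $1$. Applying $\sigma_t^{(1)}$, we obtain $\theta(\sigma_tB)=\sum_iX_i\,\sigma_t(C_i(t))$. Hence $\psi(A\sigma_t(B))$ is the value on the lower line of
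\begin{equation*}
 f_{A,B}(u)=\sum_i\varphi\big(\theta(A)X_i\;\sigma_u(C_i(u))\big).
\end{equation*}
By the KMS condition for $\varphi$, this function is defined in the strip and $D^nf_{A,B}\in H^\infty$.

Let $\Omega$ be the GNS vector of $\varphi$, $J$ its modular conjugation, and $j(Y)=JY^*J$. The map $j$ is an antihomomorphism into the commutant, and $\varphi(Y\sigma_{t+i\beta/2}(C))=\langle\Omega,j(Y)\sigma_t(C)\Omega\rangle$. For $u=t+i\beta/2$ we therefore have
\begin{equation*}
 f_{A,B}(u)=\langle J\theta(A)\Omega,\;\pi_u(B)\Omega\rangle,\qquad\pi_u(B)=\sum_ij(X_i)\,\sigma_t(C_i(u)).
\end{equation*}
The map $C\otimes X^\T\mapsto j(X)\sigma_t(C)$ is a $*$-homomorphism, and $L^\T$ is unitary on the upper line. By \eqref{Ci}, $\pi_u$ is a unital $*$-representation of $\A_n$.

In particular $f_{A,B}$ is bounded on both lines, so $f_{A,B}\in H^\infty$ by (H3). For self-adjoint $B$, the function $f_{1,B}$ is real on both lines, hence constant. Thus $\psi$ is $\sigma$-invariant, and $\|\pi_u(B)\Omega\|^2=f_{1,B^*B}(u)=\psi(B^*B)$. So $|f_{A,B}|^2\le\psi(A^*A)\psi(B^*B)$ on the upper line, and Lemma~\ref{criterion} applies.
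\end{proof}

By Lemma~\ref{shift}, any limit point of $N^{-1}\sum_{j<N}\varphi\circ\theta^j$ is an invariant KMS state. It remains to compute the energy of such a state $\omega$.

Let $\M$ be the von Neumann algebra generated by $\A$ in the GNS representation of $\omega$, and $\mathcal Z$ its center. The state $\omega$ is faithful on $\M$. The shift extends to $\M$, and $\M=\End(V)\otimes\theta(\M)$. In particular $\theta$ restricts to an automorphism of $\mathcal Z$. We define
\begin{equation*}
 \E(X\otimes\theta(Y))=\Tr(X)\,Y,\qquad\mathcal R_u(X)=\E(X\cR_1(u)),\qquad X\in\End(V),\ Y\in\M .
\end{equation*}
The map $\mathcal R_u$ sends $\End(V)$ to itself, and its matrix in the basis $(e_{ij})$ is $R(u)^\T$. On the upper line, the unitarity of $R^\T$ reads $\Tr_1(\cR_1X_2\cR_1^*)=\Tr(X)$. Hence, on this line,
\begin{equation}\label{dualunit}
 \E\big(\cR_1(u)\,\theta(Y)\,\cR_1(u)^*\big)=\theta(\E(Y)),\qquad Y\in\M .
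\end{equation}

The next result completes the proof of Theorem~\ref{main}. It also constructs the half infinite line of vertices, whose existence is postulated in \cite{JMN}, and proves the simplest of the difference equations proposed there.

\begin{theorem}\label{halfline}{\em Half line transfer matrix}\par\noindent
Let $\omega$ be an invariant KMS state. Then $\omega(h)=0$, and there is a bounded function $w:\Sigma\to\M$, weakly continuous and holomorphic inside, with the following properties.
\begin{enumerate}
\item $w(0)=1$, $w(t)$ is unitary, $\Ad_{w(t)}=\alpha_t$, and $w(u)=\cR_1(u)\,\theta(w(u))$.
\item For $\zeta\in\mathcal Z$ and $X\in\A_1$, the function $G(\zeta,X;u)=\omega(\zeta Xw(u))$ extends holomorphically to $-\beta<\im u<\beta/2$. It is bounded there by a constant times $\|\zeta\|\,\|X\|$, and
\begin{equation}\label{difference}
 G(\theta(\zeta),X;u-i\beta)=G(\zeta,\mathcal R_u(X);u),\qquad u\in\Sigma .
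\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\chi=\omega\circ\E=\Tr\otimes\omega$. Its modular group is $s\mapsto\sigma^{(1)}_{-\beta s}$. We denote by $\rho$ and $\hat\rho=1\otimes\theta(\rho)$ the densities of $\omega$ and $\chi$ in Haagerup's space $L^1(\M)$, and by $\tr$ its trace. Consider the Connes cocycle
\begin{equation*}
 w(u)=\hat\rho^{\,iu/\beta}\rho^{-iu/\beta}.
\end{equation*}
For real $t$ it is unitary and implements $\sigma^{(1)}_{-t}\sigma_t=\alpha_t$.

For positive $Y$ one has $Y\le d\,\theta\E(Y)$, so $\omega\le d\,\chi$. By Connes' theorem on dominated functionals \cite[Thm.~VIII.3.17]{Tak}, $w$ extends to $\Sigma$ with the stated regularity, and $\rho^{1/2}=\hat\rho^{1/2}w(i\beta/2)$. Multiply this identity on the left by $\theta(Y)$ and take $L^2$ norms. With $w=w(i\beta/2)$, we get
\begin{equation*}
 \tr(Y\rho Y^*)=\tr\big(Y\rho^{1/2}\,\E(ww^*)\,\rho^{1/2}Y^*\big),\qquad Y\in\M .
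\end{equation*}
Thus $\E(ww^*)=1$. Since $w(t+u)=\sigma^{(1)}_{-t}(w(u))\,w(t)$, this holds on the whole upper line.

By H\"older's inequality, $G(\zeta,X;u)=\tr(\zeta X\hat\rho^{\,iu/\beta}\rho^{1-iu/\beta})$ is also bounded and holomorphic for $-\beta<\im u<0$, and continuous up to the boundary. By Morera's theorem it is holomorphic across the real axis. In particular $\omega(w(t))=1+i\nu t+O(t^2)$ for some real $\nu$. By unitarity, $(w(t)-1)\Omega$ and $(w(t)^*-1)\Omega$ are $O(t)$.

By \eqref{alpha}, the unitary $\cR_1(t)\theta(w(t))$ also implements $\alpha_t$. So there is a unitary $c(t)\in\mathcal Z$ such that
\begin{equation}\label{defc}
 w(t)=\cR_1(t)\,\theta\big(c(t)w(t)\big).
\end{equation}
The previous estimates give
\begin{equation}\label{expand}
 \omega(c(t))=\omega\big(\cR_1(t)^*\,w(t)\,\theta(w(t)^*)\big)=1-it\,\omega(h)+O(t^2).
\end{equation}

We now continue $\omega(c(t))$ to the strip. Let $Y(u)=\E\big(\mathcal R_u^{-1}(1)\,w(u)\big)$, so that $DY$ is bounded and holomorphic. By \eqref{defc}, $Y(t)=c(t)w(t)$. Hence $w=\cR_1\theta(Y)$ on the lower line, and by continuation wherever $D\neq0$. By \eqref{dualunit}, $\E(YY^*)=1$ on the upper line. Define
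\begin{equation*}
 \gamma(u)=\tr\big(\hat\rho^{-iu/\beta}\,Y(u)\,\rho^{1+iu/\beta}\big).
\end{equation*}
By H\"older's inequality, $D\gamma\in H^\infty$. On the lower line, $\gamma(t)=\omega(c(t))$. On the upper line,
\begin{equation*}
 |\gamma|^2\le\|\hat\rho^{1/2}Y\|_2^2=\omega(\E(YY^*))=1 .
\end{equation*}
By (H3), $\gamma\in H^\infty$ and $|\gamma|\le1$.

Since $u/(u+i)$ is outer, \eqref{expand} and (H3) show that $(1-\gamma(u))/u\in H^\infty$. Its boundary value is continuous at $0$, where it equals $i\omega(h)$. Hence $1-\gamma(iy)=-y\,\omega(h)+o(y)$. As $|\gamma|\le1$, we get $\omega(h)\le0$, and so $\omega(h)=0$ by Lemma~\ref{julia}.

The non negative harmonic function $1-\mathrm{Re}\,\gamma$ is now $o(y)$ at $u=iy$. It vanishes identically by Harnack's inequality. Since $\omega$ is faithful, $c(t)=1$, which proves property 1.

Finally, $\theta(\zeta)X$ commutes with $\hat\rho$. Therefore
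\begin{equation*}
 G(\theta(\zeta),X;t-i\beta)=\chi\big(\theta(\zeta)Xw(t)\big)=\omega\big(\zeta\,\E(X\cR_1(t))\,w(t)\big),
\end{equation*}
by property 1. This is \eqref{difference} on the lower line, and the general case follows by continuation.
\end{proof}

\section{Ground States in the Rational and $U_q(A_r^{(1)})$ Cases}

\subsection{The rational case}

Half line algebras of type III$_1$ have been found in critical free fermion chains \cite{LSW}. Theorem~\ref{main} gives the same property for interacting chains.

\begin{theorem}
Let $\omega$ be an invariant ground state of the rational $SU(d)$ chain or of the rational chain of spin $s$. The modular group of the half line algebra $\M$ is $\tau\mapsto\sigma_{-\beta\tau}$, with $\beta=d$ and $\beta=2$ respectively. Almost every factor in the central decomposition of $\M$ is of type {\rm III}$_1$.
\end{theorem}

\begin{proof}
The first statement is Theorem~\ref{main}. In both cases $\Ad_{\cR(t)}\to\Ad_P$ as $t\to\pm\infty$. By \eqref{cabled}, $\sigma^{(n)}_{-t}\sigma_t(A)\to\theta^n(A)$ for local $A$. For $B\in\A_n$ it follows that
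\begin{equation*}
 \|[A,\sigma_{-t}(B)]\|=\|[\sigma^{(n)}_{-t}\sigma_t(A),B]\|\longrightarrow0 .
\end{equation*}
The central decomposition writes $\omega$ as an integral of factor KMS states $\varphi$ \cite[Thm.~5.3.30]{BR}. For such a state, every weak limit point of $\sigma_t(B)$ is central, hence equal to $\varphi(B)$. So the modular group fixes only the scalars. A factor other than $\C$ with a faithful normal state of trivial centralizer is of type III$_1$ \cite{Lon}.
\end{proof}

For $d=2$ we have $\beta P=4\,\mathbf S\cdot\mathbf S+1$, which is the statement on the Heisenberg chain made in the Introduction.

\subsection{The $U_q(A_r^{(1)})$ case}

Let $R$ be given by \eqref{Rtrig}, $\varepsilon=e^{2\pi i/d}$ and $Z=\sum_i\varepsilon^ie_{ii}$. We write $(a;p)_\infty=\prod_{l\ge0}(1-ap^l)$. The constant $m_k$ below was computed by Koyama \cite{Koy}, assuming the identification of the half line with a level one module. For $r=1$ it is Baxter's polarization of the 6-Vertex model, for which see \cite{KMT,FK}.

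\begin{theorem}
Let $\omega$ be any invariant ground state of the $U_q(A_r^{(1)})$ chain, with $-1<q<0$. The non zero spectrum of the modular operator of the half line is contained in $q^{2\Z}$. For every integer $k$,
\begin{equation*}
 \lim_{j\to\infty}\varepsilon^{jk}\,\omega\big(Z_1^k\,Z_{j+1}^{-k}\big)=m_k^2,\qquad m_k=\frac{(q^2;q^2)_\infty^2}{(q^2\varepsilon^k;q^2)_\infty\,(q^2\varepsilon^{-k};q^2)_\infty}.
\end{equation*}
\end{theorem}

\begin{proof}
The matrix $\cR(2\pi)$ is scalar, so \eqref{boostB} gives $\sigma_{2\pi}=\id$. As $e^{-\beta}=q^2$, the first statement follows from Theorem~\ref{main}.

In Remark~\ref{normalization}, the function $\log|\kappa/z|$ equals $\log|1-x^2z^{-d}|$ for $|z|=1$ and $\log|1-z^d|$ for $|z|=x$. Both have mean zero, and they are invariant under $z\mapsto\varepsilon z$ and $z\mapsto\bar z$. Hence $\kappa=z\exp\sum_{l\ne0}\kappa_lz^{dl}$ with real $\kappa_l$. Since $\Tr_1\cR_0$ is the eigenvalue \eqref{eigen} with $\eta=1$, we get
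\begin{equation*}
 \mathcal R_u(1)=\frac{(1-z^d)(1-x^2/z)}{1-z}\,\exp\Big(-\sum_{l\ne0}\kappa_lz^{dl}\Big)=\frac{G_0(x^{-2}z)}{G_0(z)},
\end{equation*}
where
\begin{equation*}
 G_0(z)=\frac{(x^{2d}z^d;x^{2d})_\infty}{(x^2z;x^2)_\infty\,(x^2/z;x^2)_\infty}\,\exp\sum_{l\ne0}\frac{\kappa_lz^{dl}}{1-x^{-2dl}} .
\end{equation*}
This function is holomorphic and has no zero for $x\le|z|<x^{-2}$.

For $\zeta\in\mathcal Z$, put $\Gamma_\zeta(u)=G(\zeta,1;u)/G_0(e^{iu})$. On $-3\beta/4\le\im u\le\beta/2$ it is bounded by a constant times $\|\zeta\|$. Equation \eqref{difference} becomes $\Gamma_{\theta(\zeta)}(u-i\beta)=\Gamma_\zeta(u)$. Since $\theta$ is an automorphism of $\mathcal Z$, this continues each $\Gamma_\zeta$ to a bounded entire function, which is constant. At $t=2\pi k/d$ we obtain
\begin{equation}\label{central}
 \omega(\zeta\,w(t))=\omega(\zeta)\,G_0(\varepsilon^k)/G_0(1)=m_k\,\omega(\zeta),\qquad\zeta\in\mathcal Z .
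\end{equation}

For this value of $t$, \eqref{Rtrig} gives $\cR_1(t)=\varepsilon^{-k}Z_1^{-k}Z_2^k$. By \eqref{alpha}, $\alpha_t=\Ad_{Z_1^{-k}}$. Hence $w(t)=Z_1^{-k}\zeta_k$ for a unitary $\zeta_k\in\mathcal Z$. The relation $w=\cR_1\theta(w)$ then gives $\theta(\zeta_k)=\varepsilon^k\zeta_k$, so that
\begin{equation*}
 \varepsilon^{jk}\,Z_1^kZ_{j+1}^{-k}=w(t)^*\,\theta^j(w(t)).
\end{equation*}
Every weak limit point of $\theta^j(w(t))$ is central. By \eqref{central} and the invariance of $\omega$, it equals the real number $m_k$. The required limit is therefore $m_k\,\omega(w(t)^*)=m_k^2$.
\end{proof}

\section{Conclusion}

We have characterized the translation invariant ground states of non degenerate crossing unitary chains by the KMS condition for the boost, and we have constructed their half line transfer matrix. Several questions are not settled here.

The first concerns uniqueness. Theorem~\ref{main} identifies the modular group of every invariant ground state, but it does not count these states. For the rational chains one expects a single one, and it would be enough to prove that the boost has only one KMS state.

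The second is to weaken the non degeneracy condition. It fails when $R^\T$ is singular inside the strip, as for the attractive XXZ chain. Only part 1 of Theorem~\ref{main} is proved in that case. The elliptic Belavin solutions with $r\ge2$ are not covered at all, since we know of no scalar product which makes them unitary.

The third is the question of \cite{BRT}. In the ordered cases, $\M$ should act on a sum of integrable highest weight modules, and $w(u)$ should be a product of intertwiners. We have not proved this identification, nor evaluated the universal Vertex-IRF transformation in these modules. Theorem~\ref{halfline} provides the operators of the lattice model with which the result has to be compared.

\section{Appendix}
\subsection{Proof of Proposition~\ref{boost}}

Let $\sigma^N_t=\Ad_{\exp(itK_N)}$ and $A\in\A_m$, and let $X$ be supported on the sites $j\ge l>m$. We use the Lieb-Robinson iteration \cite[\S6.2.1]{BR}. It bounds $\|[\sigma_t^N(A),X]\|$ by a sum over chains of overlapping bonds going from the support of $A$ to that of $X$. After the first bond there are at most three choices at each step, and the $k$-th bond has norm at most $(m+k)\|h\|$. Hence
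\begin{equation}\label{LR}
 \|[\sigma^N_t(A),X]\|\le C_A\,\|X\|\sum_{k\ge l-m-1}\binom{m+k}{k}(C|t|)^k,
\end{equation}
where $C$ depends only on $\|h\|$. For $|t|\le t_0=1/(2C)$, the right hand side decays exponentially in $l$, uniformly in $N$. Now
\begin{equation*}
 \|\sigma_t^{N+1}(A)-\sigma_t^N(A)\|\le|t|\,N\sup_{|s|\le|t|}\|[h_N,\sigma_s^N(A)]\| .
\end{equation*}
So $\sigma_t^N$ converges strongly, uniformly for $|t|\le t_0$. By the group law, it converges for all $t$.

The right hand side of \eqref{alpha} does not change when $N$ is increased. It thus defines an endomorphism $\tilde\alpha_t$ of $\A$, which is the strong limit of $\Ad_{U_N(t)}$. Differentiating the Yang-Baxter equation at the point where one argument vanishes gives Sutherland's identity
\begin{equation*}
 i\,(\cR_j\cR_{j+1}h_j-h_{j+1}\cR_j\cR_{j+1})=\cR_j'\cR_{j+1}-\cR_j\cR'_{j+1}.
\end{equation*}
We insert it in $U_N$, multiply by $j$ and sum over $j<N$. The result is
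\begin{equation*}
 U_N'+i\,\theta(K_N)U_N-i\,U_NK_N=N\,U_N\,\cR_N^{-1}\cR_N' .
\end{equation*}
Let $V_N(s)=e^{is\theta(K_N)}U_N(t+s)e^{-isK_N}$. For local $A$, the previous identity gives
\begin{equation*}
 \Big\|\frac{d}{ds}\Ad_{V_N(s)}(A)\Big\|=N\,\big\|\big[(\cR_N^{-1}\cR_N')(t+s),\ \sigma^N_{-s}(A)\big]\big\| .
\end{equation*}
By \eqref{LR}, this tends to $0$ uniformly for $|s|\le t_0$. Hence $\sigma_s^{(1)}\tilde\alpha_{t+s}\sigma_{-s}=\tilde\alpha_t$ for all $t$ and small $s$, and then for all $s$ by iteration. Taking $t=0$ gives $\tilde\alpha_s=\sigma^{(1)}_{-s}\sigma_s=\alpha_s$. \qed

\end{document}
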